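\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
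\newcommand{\fW}{\mathfrak W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Coh}{\mathfrak{Coh}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}
\title{Rationality of K-theoretic Donaldson series\\ of rational surfaces in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a smooth projective rational surface over $\bC$. Its \emph{K-theoretic Donaldson invariants} are the Euler characteristics of Donaldson line bundles on moduli of semistable sheaves on $S$. We prove that their generating series over $c_2$ is a rational function of $q$, with poles only at $q=0$ and $q=1$, for every rank $r\ge 2$, first Chern class and polarization. The same holds after inserting arbitrary K-theoretic descendents. This extends a theorem of G\"ottsche in rank two, by a method which needs no modular forms.
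\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

In this paper $S$ is a smooth projective rational surface over $\bC$, and $r\ge 2$ is an integer. We answer Problem \ref{prob} below, on the rationality of the generating series of rank $r$ K-theoretic Donaldson invariants of $S$. Our tools are non-abelian localization, the moduli of perverse coherent sheaves on a blow-up, and elementary modifications at a point. Notation is explained further in \S\ref{s2}.

\begin{dfn}
\label{def1}
Fix an ample class $H$ and $c_1\in\Pic(S)$. For $n\in\bZ$, let $v_n\in K(S)$ be the class of rank $r$ with Chern classes $c_1$ and $c_2=n$. Write $\fM^H(v_n)$ for the derived moduli stack of Gieseker $H$-semistable sheaves of class $v_n$. Let $\bE$ be the universal sheaf on $S\times\fM^H(v_n)$, and $\pi$ the second projection. For $\alpha\in K(S)$ put
\[
\an{\alpha}=R\pi_*(\bE\otimes\alpha),\qquad \lambda(\alpha)=\det\an{\alpha}.
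\]
If $u\in K(S)$ has rank zero then $\chi(v_n\cdot u)$ is independent of $n$. When it vanishes, $\lambda(u)$ is a \emph{Donaldson line bundle}, often written $\mu(L)$ with $L=-c_1(u)$. The integer $\chi(\fM^H(v_n),\lambda(u))$ is then a \emph{K-theoretic Donaldson invariant}.
\end{dfn}

If $K_S\cdot H<0$, for instance if $S$ is a del Pezzo surface, then $\fM^H(v_n)$ is a smooth classical stack. If moreover $\lambda(u)$ descends to the projective moduli scheme, as it does when $r$ and $c_1\cdot H$ are coprime, the invariant is the ordinary holomorphic Euler characteristic there. For other $H$ it is a virtual Euler characteristic. These numbers are the analogues for surfaces of the Verlinde numbers of curves.

\begin{prob}
\label{prob}
Is\/ $\sum_{n\in\bZ}\chi(\fM^H(v_n),\lambda(u))\,q^n$ the Laurent expansion of a rational function of\/ $q$? If so, where are its poles?
\end{prob}

A positive answer is expected from Le Potier's strange duality conjecture. For suitable $u$, this identifies the sections of $\lambda(u)$ with the dual of the sections of a line bundle, depending linearly on $n$, on a \emph{fixed} moduli space of one-dimensional sheaves. By contrast, the dimension of $\fM^H(v_n)$ grows like $2rn$.

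The rank one analogue of the series is $(1-q)^{-\chi(L)}$, see Ellingsrud--G\"ottsche--Lehn \cite{EGL}, and Arbesfeld \cite{Arb} proved the rationality of K-theoretic descendent series of Hilbert schemes of points. In rank two, Danila \cite{Dan} treated line bundles of low degree on $\bP^2$. G\"ottsche--Nakajima--Yoshioka \cite{GNY} expressed the rank two wall-crossing terms by modular forms, and G\"ottsche--Yuan \cite{GY} deduced closed formulae for certain $L$. G\"ottsche \cite{Got} then proved rationality in rank two for all $L$, with insertions of a point class, on $\bP^2$, on $\bP^1\times\bP^1$, and on blow-ups of $\bP^2$ with $H$ in an open part of the ample cone. For $r\ge 3$ there are results on strange duality for $L$ of low degree, see Yuan \cite{Yua}, but as far as we know Problem \ref{prob} was open even for $\bP^2$. For surfaces with $p_g>0$ there are conjectural formulae in terms of Seiberg--Witten invariants \cite{GK,GKW}.

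We settle the problem with no restriction on $S,H,r,c_1$ or $u$.

\begin{thm}
\label{thm1}
The series in Problem\/ {\rm\ref{prob}} lies in $\bQ[q,q^{-1},(1-q)^{-1}]$. Equivalently, $\chi(\fM^H(v_n),\lambda(u))$ is a polynomial in $n$ for $n\gg0$.
\end{thm}

The proof is an induction which passes through many other tautological classes, and it gives a stronger statement.

\begin{dfn}
\label{def2}
The \emph{descendent algebra} $\cD(S)$ is the commutative $\bQ$-algebra generated by symbols $\tau_k(\alpha)$, for $k\in\bZ\setminus\{0\}$ and $\alpha\in K(S)$, and $\lambda(u)$, for $u\in K(S)$ of rank zero. The relations are that $\tau_k$ is additive, $\lambda(0)=1$, and $\lambda(u+u')=\lambda(u)\lambda(u')$. Thus $\cD(S)$ is spanned by the \emph{monomials}
\begin{equation}
F=\lambda(u)\,\tau_{k_1}(\alpha_1)\cdots\tau_{k_l}(\alpha_l).
\label{mono}
\end{equation}
On any moduli stack of sheaves on $S$ we interpret $\lambda(u)$ as $\det\an{u}$, and $\tau_k(\alpha)$ as $\psi^k\an{\alpha}$. Here $\psi^k$ is the Adams operation, with $\psi^{-k}V=\psi^kV^\vee$.
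\end{dfn}

By Newton's identities, every product of Schur functors of classes $\an{\alpha}$ and $\an{\alpha}^\vee$ comes from an element of $\cD(S)$ which is independent of $n$. The class of the diagonal of $S$ lies in $K(S)\otimes K(S)$, so the same is true of Schur functors of the tangent complex.

\begin{thm}
\label{thm2}
For every ample $H,$ every $c_1\in\Pic(S)$ and every $F\in\cD(S),$
\[
\sum_{n\in\bZ}\chi(\fM^H(v_n),F)\,q^n\in\bQ[q,q^{-1},(1-q)^{-1}].
\]
Changing $H$ changes this series by a Laurent polynomial.
\end{thm}

Theorem \ref{thm1} is the case $F=\lambda(u)$. We do not determine the order of the pole at $q=1$, so we do not prove the finer predictions of \cite{Got} on the shape of the rational function. Nor do we treat irrational surfaces.

The proof of Theorem \ref{thm2}, in \S\ref{s3}, has the following steps.
\begin{itemize}
\item[(i)] A weight estimate shows that crossing walls in the ample cone affects only finitely many $n$. Suppose $S$ is ruled with fibre class $f$, and $c_1(u)\cdot f=r$. Then the estimate is uniform as the polarization tends to $f$. If $r\nmid c_1\cdot f$, the moduli stacks near $f$ are empty, so the series is a Laurent polynomial.
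\item[(ii)] Modifying a sheaf at a point relates $n$ to $n+1$. This gives a quadratic equation, depending on $q$, for the series $Y(z)=\sum_i(-z)^i\Lambda^i\an{\pt}$.
\item[(iii)] After blowing up, we may assume that $S$ is ruled, that $r\nmid c_1\cdot f$, and that an exceptional curve $C$ is a section. It remains to change $c_1(u)$ by a multiple of $C$, so as to reach the value $c_1(u)\cdot f=r$ in (i).
\item[(iv)] The class $V_a=\an{\cO_C(a-1)}$ is a vector bundle on a moduli stack of perverse coherent sheaves. For large $k$, and larger $a$, this lets us trade an insertion $\Lambda^kV_a$ for one involving $\det V_a$, which changes $c_1(u)$ by $C$.
\item[(v)] We remove the insertion $\Lambda^kV_a$ by descending induction on $k$, using (ii). At each step we must invert $1-q\sigma$, where $\sigma$ is the shift $a\mapsto a-1$. This is possible away from $q=1$ because $\sigma$ is unipotent.
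\end{itemize}

In rank two, the finiteness of wall-crossing, and the plan of blowing up to reach a ruled surface with a better line bundle, are due to G\"ottsche--Yuan \cite{GY} and G\"ottsche \cite{Got}. There the line bundle is changed using identities between theta functions. Steps (iv) and (v) replace these identities, and are the main new point. The weight estimates follow Teleman \cite{Tel} and Teleman--Woodward \cite{TW}; see Karpov--Moreira \cite{KM1} for a general theory of wall-crossing by non-abelian localization. The chambers on the blow-up, and their use in proving blow-up formulae, come from Nakajima--Yoshioka \cite{NY2,NY3}. The equation in (ii) is a form of Nekrasov's $qq$-character identity \cite{Nek}, and the correspondence behind it is studied by Negu\c t \cite{Neg}. The technique of extracting rationality from the unipotence of twisting by a line bundle, which enters in (v), is used for stable pairs on 3-folds by Anderson--Joyce \cite[\S3.1]{AJ}.

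\section{Background material}
\label{s2}

Our reference for semistable sheaves is Huybrechts--Lehn \cite{HuLe}.

\subsection{Sheaves on rational surfaces}
\label{s21}

All points of $S$ have the same class $\pt\in K(S)$. We write $\chi(v,w)$ for the Euler form, and $\chi(v\cdot w)$ for the Euler characteristic of the product. For a class $v$ of rank $r_v>0$, put
\[
\delta(v)=\bigl(c_1(v)^2-2r_v\ch_2(v)\bigr)/2r_v^2 .
\]
Then $\delta(v_n)-n/r$ is independent of $n$. Suppose $v=w+w'$, where $w,w'$ have ranks $r_1,r_2>0$, and put $\xi=c_1(w)/r_1-c_1(w')/r_2$. For $u$ of rank zero, direct computation and Riemann--Roch give
\begin{align}
r_v\delta(v)&=r_1\delta(w)+r_2\delta(w')-\tfrac{r_1r_2}{2r_v}\,\xi^2,
\label{num1}\\
-\chi(w,w')&=r_1r_2\bigl(\delta(w)+\delta(w')-\tfrac12\xi^2-\tfrac12K_S\cdot\xi-1\bigr),
\label{num2}\\
\chi(w\cdot u)&=\tfrac{r_1}{r_v}\chi(v\cdot u)+\tfrac{r_1r_2}{r_v}\,\xi\cdot c_1(u).
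\label{num3}
\end{align}

For a nonzero nef class $A$, let $\fN^A(v)$ be the stack of torsion-free sheaves of class $v$ which are semistable for the slope $\mu_A=c_1\cdot A/\rank$. If $A$ is ample, this is an open substack of finite type of the stack of coherent sheaves. Its open substack $\fM^A(v)$ has a projective good moduli space. We use two facts, valid for any nonzero nef $A$.
\begin{itemize}
\item[(B)] If $\fN^A(v)\ne\emptyset$ then $\delta(v)\ge0$. This follows from Bogomolov's theorem in the form \cite[Th.~7.3.3]{HuLe}: a torsion-free sheaf with $\delta<0$ has a subsheaf whose class $\xi$ lies in the positive cone.
\item[(S)] If $K_S\cdot A<0$ and $E,E'$ are $\mu_A$-semistable of equal slope, then $\Ext^2(E,E')=\Hom(E',E\otimes K_S)^*=0$.
\end{itemize}

\subsection{Non-abelian localization}
\label{s22}

The derived stack $\Coh(S)$ of coherent sheaves on $S$ is quasi-smooth, with tangent complex $\RHom(E,E)[1]$ at $E$. Our moduli stacks of sheaves are open in it. Where $\Ext^2(E,E)=0$ they are smooth classical stacks, of dimension $-\chi(E,E)$.

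Call a derived stack $\fX$ \emph{cohomologically finite} if every perfect complex on $\fX$ has finite-dimensional total cohomology. Then $\chi(\fX,-)$ is defined on the Grothendieck group of perfect complexes. Products of stacks $\fM^H(v)$ are cohomologically finite, since they are quasi-smooth with projective good moduli spaces.

\begin{dfn}
\label{def3}
Let $\gamma=(\fX_1,\ldots,\fX_s)$ be a tuple of open substacks of finite type of $\Coh(S)$. Its \emph{centre} is $\fZ_\gamma=\prod_i\fX_i$. Let $\fS_\gamma$ be the stack of filtered sheaves $0=E_0\subset\cdots\subset E_s=E$ with $G_i=E_i/E_{i-1}$ in $\fX_i$. On $\fZ_\gamma$ we have perfect complexes
\[
N_\gamma=\bigoplus_{i<j}\RHom(G_i,G_j)[1],\qquad Q_\gamma=\bigoplus_{i<j}\RHom(G_j,G_i)[1].
\]
Let $\fX\subset\Coh(S)$ be open of finite type. A finite list of such tuples is a \emph{$\Theta$-stratification} of $\fX$ if the following holds on classical truncations. Forgetting the filtration identifies each $\fS_\gamma$ with a closed substack of the complement in $\fX$ of the earlier ones, and together the $\fS_\gamma$ exhaust $\fX$.
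\end{dfn}

The basic example is the stratification by Gieseker Harder--Narasimhan type, see Nitsure \cite{Nit}. The next result is the non-abelian localization theorem of Teleman--Woodward \cite{TW} in the smooth case, and of Halpern-Leistner \cite{HL1,HL2} in the quasi-smooth case.

\begin{thm}
\label{loc}
Suppose $\fX$ has a $\Theta$-stratification with cohomologically finite centres. Then $\fX$ is cohomologically finite, and for each perfect complex $F,$
\begin{equation}
\chi(\fX,F)=\sum_\gamma(-1)^{\rank N_\gamma}\chi\bigl(\fZ_\gamma,\,F|_{\fZ_\gamma}\otimes\det N_\gamma\otimes\Sym(N_\gamma\oplus Q_\gamma^\vee)\bigr).
\label{eqloc}
\end{equation}
Here $F$ is restricted along the direct sum map, and only finitely many symmetric powers contribute.
\end{thm}

In the smooth case, $\det N_\gamma\otimes\Sym N_\gamma$ comes from local cohomology along $\fS_\gamma$, and $\Sym Q_\gamma^\vee$ from pushing forward to $\fZ_\gamma$. For polarizations with $K_S\cdot H<0$, this is the only case we need.

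Let $\mathbb G_m$ scale $G_1,\ldots,G_i$, and let $w,w'$ be the classes of $E_i$ and $E/E_i$. This defines a central subgroup of the stabilizers of $\fZ_\gamma$, so classes of nonzero weight have Euler characteristic zero. Now $\det N_\gamma$ has weight $\chi(w,w')$, and $\Sym(N_\gamma\oplus Q_\gamma^\vee)$ has weights $\le0$. Hence
\begin{equation}
\text{the term $\gamma$ of \eqref{eqloc} is zero if all weights of $F|_{\fZ_\gamma}$ are $<-\chi(w,w')$.}
\label{van}
\end{equation}

\subsection{Projectivizations of two-term complexes}
\label{s23}

We set $\Sym^k=\Lambda^k=0$ for $k<0$. In K-theory, $\Sym^k(-V)=(-1)^k\Lambda^kV$.

\begin{lem}
\label{proj}
Let $W=[W^0\to W^1]$ be a complex of vector bundles, of rank $\rho\in\bZ,$ on a smooth stack $\fX$. Let $\varpi:\bP(W)\to\fX$ parametrize lines $\cO(-1)$ in the kernels of the fibres of\/ $W^0\to W^1$. If\/ $\bP(W)$ is empty or has dimension $\dim\fX+\rho-1,$ then in K-theory
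\[
R\varpi_*\cO(k)=\Sym^kW^\vee+(-1)^{\rho-1}\det W\cdot\Sym^{-k-\rho}W\qquad\text{for all\/ }k\in\bZ.
\]
\end{lem}

\begin{proof}
For $W^1=0$ this is the cohomology of a projective bundle. In general, $\bP(W)$ is the zero locus of a section of $W^1(1)$ on $\bP(W^0)$. The section is regular by the dimension hypothesis, so $\cO_{\bP(W)}=\sum_i(-1)^i\Lambda^i(W^1)^\vee(-i)$. Apply the first case to each term. For the second summand, use $\Lambda^i(W^1)^\vee=(\det W^1)^{-1}\Lambda^{\rank W^1-i}W^1$.
\end{proof}

Open substacks of finite type of $\Coh(S)$ have truncations which are quotients of quasi-projective schemes by general linear groups. So on the smooth ones, every perfect complex of amplitude $[0,1]$ has the form $W$ above.

\subsection{Perverse coherent sheaves on a blow-up}
\label{s24}

Let $H$ be ample on $S$ with $K_S\cdot H<0$. Such $H$ exist, as $K_S$ is not pseudo-effective. Let $p:X\to S$ be the blow-up at a point $x$, with exceptional curve $C$. For $a\in\bZ$ put
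\[
e_a=\cO_C(-a-1),\qquad V_a=\an{\cO_C(a-1)}.
\]
Then $\RHom(e_a,e_a)=\bC$ and $e_a\otimes K_X=e_{a+1}$. Duality gives
\begin{equation}
V_a\cong\RHom(e_{a-1},\bE)[1],\qquad V_a^\vee\cong\RHom(\bE,e_a)[1].
\label{Va}
\end{equation}
On sheaves of rank $r$ and class $v$, the complex $V_a$ has rank
\[
\rho_a(v)=c_1(v)\cdot C+ra,
\]
which is independent of $c_2(v)$.

\begin{dfn}
Call a coherent sheaf $E$ on $X$ \emph{admissible} if $E|_{X\setminus C}$ is the restriction of a torsion-free $\mu_H$-semistable sheaf on $S$. For $v\in K(X)$ of rank $r$, define stacks of admissible sheaves of class $v$ by the conditions
\begin{align*}
\fN^a(v):&\quad\Hom(E,e_a)=0=\Hom(e_{a-1},E),\\
\fW^a(v):&\quad\Hom(E,e_{a+1})=0=\Hom(e_{a-1},E).
\end{align*}
Put $\fN^\infty(v)=\fN^{p^*H}(v)$, the stack of torsion-free admissible sheaves.
\end{dfn}

The sheaf $e_{a+1}$ embeds in $e_a$, and $e_{a-1}$ is a quotient of $e_a^{\oplus2}$. So $\fW^a(v)$ contains both $\fN^a(v)$ and $\fN^{a+1}(v)$. The next result is essentially due to Nakajima--Yoshioka \cite{NY2}. We include a proof because we allow strictly semistable sheaves.

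\begin{prop}
\label{blow}
{\bf(a)} The stacks $\fN^a(v)$ and\/ $\fW^a(v)$ are smooth, of finite type, and open in $\Coh(X)$. The stack $\fN^a(v)$ is cohomologically finite, and\/ $V_a$ is a vector bundle on it.
\smallskip

\noindent{\bf(b)} The map $E\mapsto G=p_*E$ identifies $\fN^0(v)$ with the relative Grassmannian of\/ $\rho_0(v)$-dimensional subspaces of\/ $\Hom(e_0,p^*G)$ over $\fN^H(Rp_*v)$.
\smallskip

\noindent{\bf(c)} The stack $\fW^a(v)$ has two $\Theta$-stratifications, indexed by $j=\dim U\ge0$. Their strata consist respectively of all extensions
\begin{align}
&0\to E'\to E\to e_a\otimes U\to0, && E'\in\fN^a(v-je_a),
\label{ext1}\\
&0\to e_a\otimes U\to E\to E''\to0, && E''\in\fN^{a+1}(v-je_a).
\label{ext2}
\end{align}

\noindent{\bf(d)} For fixed $v$ we have $\fN^a(v)=\fN^\infty(v)$ when $a\gg0$.
\end{prop}

\begin{proof}
\emph{Openness.} Twisting by $\cO(-aC)$, we may take $a=0$. If $\Hom(E,e_1)=0$ then $H^1(E|_C)=0$, so $R^1p_*E=0$ by the theorem on formal functions. Hence $p_*$ takes flat families of such sheaves to flat families, compatibly with base change. Also $\Hom(\cO_C,E)=\Hom(\cO_x,p_*E)$. So such an $E$ lies in $\fW^0(v)$ exactly when $p_*E$ is torsion-free and $\mu_H$-semistable. This is an open condition, as is the vanishing of a $\Hom$ group.

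\smallskip\noindent
\emph{Smoothness.} Let $E\in\fW^a(v)$, and suppose $I\ne0$ is the image of a map $E\to E\otimes K_X$. By (S), $I$ is supported on $C$. Since $\Hom(I,e_{a+1})=0$, the sheaf $I|_C$ is generated by maps from $e_a$. Let $t$ be maximal with $\mathcal I_C^tI\ne0$. Then $\mathcal I_C^tI$ is a quotient of $I|_C\otimes\cO_C(t)$, so it too is generated by maps from $e_a$. This contradicts
\[
\Hom(e_a,E\otimes K_X)=\Hom(e_{a-1},E)=0.
\]
Thus $\Ext^2(E,E)=0$. Serre duality also gives $\Ext^2(E,e_a)=\Ext^2(e_a,E)=0$. By \eqref{Va}, $V_a$ is a vector bundle on $\fN^a(v)$. In particular $\rho_a(v)\ge0$ if $\fN^a(v)\ne\emptyset$.

\smallskip\noindent
\emph{The filtrations.} Let $E\in\fW^a(v)$. The image of $E\to e_a\otimes\Hom(E,e_a)^*$ is a sum of line bundles on $C$ of degree $\le-a-1$. None has smaller degree, as $\Hom(E,e_{a+1})=0$. So the image is $e_a\otimes U$ for a subspace $U$, which must be all of $\Hom(E,e_a)^*$. The kernel $E'$ has $\Hom(E',e_a)=0$ because $\Ext^1(e_a,e_a)=0$. This gives \eqref{ext1}.

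Likewise the image of $e_a\otimes\Hom(e_a,E)\to E$ is an $\cO_C$-module which is generated by maps from $e_a$ and receives no nonzero map from $e_{a-1}$. So it is a sum of copies of $e_a$, and the map is injective. The cokernel $E''$ has $\Hom(e_a,E'')=0$, which gives \eqref{ext2}.

Conversely, every extension \eqref{ext1} lies in $\fW^a(v)$ and has $U=\Hom(E,e_a)^*$, and every extension \eqref{ext2} lies in $\fW^a(v)$ and has $U=\Hom(e_a,E)$. The stack of such extensions with $\dim U=j$ is therefore the determinantal locus where this $\Hom$ group has dimension $j$. It is closed in the open substack where the dimension is $\le j$.

\smallskip\noindent
\emph{Proof of\/ {\rm(b)}.} For $E\in\fN^0(v)$, form the universal extension
\[
0\to e_0\otimes\Ext^1(E,e_0)^*\to\tilde E\to E\to0.
\]
Then $\RHom(\tilde E,e_0)=0$. By Orlov's decomposition $D^b(X)=\an{e_0,Lp^*D^b(S)}$ \cite{Orl}, we have $\tilde E=Lp^*G$ with $G=Rp_*\tilde E=p_*E$.

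Conversely, a sheaf $G\in\fN^H(Rp_*v)$ has a two-term locally free resolution. So $Lp^*G=p^*G$, and this lies in $\fN^0$. By the previous step, a subspace $U\subset\Hom(e_0,p^*G)$ gives an injection $e_0\otimes U\to p^*G$. Its cokernel $E$ has $\Hom(E,e_0)=0$, $p_*E=G$ and $\Ext^1(E,e_0)=U^*$. The two constructions are inverse, and work in families.

It follows that each $\fN^a(v)$ is projective over some $\fN^H(g)$. The latter is smooth of finite type. It is cohomologically finite by Theorem \ref{loc} for the Gieseker Harder--Narasimhan stratification. So $\fN^a(v)$ is of finite type and cohomologically finite.

\smallskip\noindent
\emph{Bounds on $j$.} From $\ch(e_a)=(0,C,-a-\frac12)$ we get
\begin{equation}
2r^2\bigl(\delta(v)-\delta(v-je_a)\bigr)=j\bigl(2\rho_a(v)+r+j\bigr).
\label{disc}
\end{equation}
Given $E\in\fN^a(v)$, pass to the quotient $E''\in\fN^{a+1}$ in \eqref{ext2}, and repeat. By \eqref{disc} and $\rho_a\ge0$, this does not increase $\delta$. The quotients stabilize, as $E$ is Noetherian. The limit lies in $\fN^b$ for all large $b$, so it is torsion-free. By (B), $\delta(v)\ge0$ whenever $\fN^a(v)\ne\emptyset$.

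Now fix any $v$. By \eqref{disc}, only finitely many $j$ occur in \eqref{ext1} and \eqref{ext2}. This completes (a) and (c). For $a\gg0$ only $j=0$ occurs, so $\fN^a(v)=\fN^{a+1}(v)$. An admissible sheaf lies in $\fN^a(v)$ for all large $a$ exactly when it is torsion-free, which proves (d).
\end{proof}

\section{Proof of Theorem \ref{thm2}}
\label{s3}

The rank $r$ is fixed throughout. Write
\[
R=\bQ[q,q^{-1},(1-q)^{-1}]\subset\bQ((q)).
\]

\subsection{Dependence on the polarization}
\label{s31}

\begin{prop}
\label{pol}
Fix $c_1,$ an ample class $H,$ and a monomial\/ $F$ as in \eqref{mono}.
\smallskip

\noindent{\bf(a)} Let $A_0$ be an ample class, or a pulled back polarization on a blow-up as in {\rm\S\ref{s24}}. Then for $n\gg0,$
\[
\chi(\fM^H(v_n),F)=\chi(\fN^H(v_n),F)=\chi(\fN^{A_0}(v_n),F).
\]

\noindent{\bf(b)} Let $S\to\bP^1$ be a morphism with general fibre $\bP^1,$ of class $f$. If\/ $r\nmid c_1\cdot f$ and\/ $c_1(u)\cdot f=r,$ then $\chi(\fN^H(v_n),F)=0$ for $n\gg0$.
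\end{prop}

\begin{proof}
In case (a) put $I=[0,1]$. In case (b) put $A_0=f$ and $I=(0,1]$. Let $A_t=(1-t)A_0+tH$. Then $A_t$ is ample for $t>0$, and $A_t^2>0$ for $t\in I$. Call a decomposition $v=w+w'$ into classes of positive rank \emph{critical at $t$} if $\xi\cdot A_t=0$ and $\delta(w),\delta(w')\ge0$. For $t\in I$ this implies $\xi^2\le0$, by the Hodge index theorem. Put $D=\sum_i|k_i|$.

\smallskip\noindent
\emph{Step 1. For $n\gg0,$ every decomposition of $v_n$ which is critical at some $t\in I$ satisfies}
\begin{equation}
\chi(w\cdot u)+D<-\chi(w,w').
\label{wt}
\end{equation}
Put $M=\frac12K_S+\frac1rc_1(u)$. If \eqref{wt} fails, then \eqref{num2} and \eqref{num3} give
\begin{equation}
\delta(w)+\delta(w')-\tfrac12\xi^2-\xi\cdot M\le c,
\label{bd}
\end{equation}
with $c$ independent of $n$, $t$ and the decomposition. The Cauchy--Schwarz inequality on $A_t^\perp$ gives
\[
(\xi\cdot M)^2\le(-\xi^2)\Bigl(\frac{(M\cdot A_t)^2}{A_t^2}-M^2\Bigr).
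\]
The last factor is bounded on $I$. In case (a) this is by compactness. In case (b) we have $M\cdot f=0$ and $A_t^2\ge t^2H^2$, so $(M\cdot A_t)^2/A_t^2\le(M\cdot H)^2/H^2$. Hence \eqref{bd} bounds the nonnegative numbers $\delta(w)$, $\delta(w')$ and $-\xi^2$. By \eqref{num1} it bounds $n$.

\smallskip\noindent
\emph{Step 2. Walls.} Let $v$ be any class of positive rank. Call $t\in(0,1)$ a \emph{wall} for $v$ if some decomposition with $\xi\cdot H\ne0$ is critical at $t$. We claim there are finitely many walls.

The classes $\xi$ lie in a lattice, and $-\xi^2$ is bounded by \eqref{num1}. In case (a), the form $-\xi^2$ is positive definite on $A_t^\perp$ uniformly in $t$, so finitely many $\xi$ occur. In case (b), the numbers $y=\xi\cdot f$ and $y'=\xi\cdot H$ are nonzero and of opposite signs. If $\nu$ is the component of $\xi$ orthogonal to $f$ and $H$, then
\[
-\xi^2=\frac{H^2y^2+2(f\cdot H)|yy'|}{(f\cdot H)^2}-\nu^2 .
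\]
Since $|y|$ is bounded below, again finitely many $\xi$ occur.

For a torsion-free sheaf of class $v$, the set of $t\in[0,1]$ at which it is $\mu_{A_t}$-semistable is closed and convex. At an endpoint in $(0,1)$, Grothendieck's boundedness lemma provides a saturated subsheaf with $\xi\cdot A_t=0$ and $\xi\cdot H\ne0$, as in \cite[\S4.C]{HuLe}. By (B), this endpoint is a wall. So $\fN^{A_t}(v)$ is constant on each open interval between walls, and is contained in the stacks at the two ends of the interval.

\smallskip\noindent
\emph{Step 3. Crossing a wall.} Fix $n$ as in Step 1, and a rational $t\in I$. Let $t'\in(0,1]$ be rational, and equal or sufficiently close to $t$. We show that
\begin{equation}
\chi(\fN^{A_t}(v_n),F)=\chi(\fM^{A_{t'}}(v_n),F).
\label{cross}
\end{equation}

The stack $\fN^{A_t}(v_n)$ is open and of finite type; when $A_t$ is not ample, this is Proposition \ref{blow}(a),(d). If $t'\ne t$, write $A_{t'}=(1-\epsilon)A_t+\epsilon A_{t''}$, where $t''\in(0,1)$ is fixed on the same side of $t$ as $t'$. The slopes $\mu_{A_{t''}}$ of subsheaves of members of $\fN^{A_t}(v_n)$ are bounded above, and the slopes $\mu_{A_t}$ lie in a discrete set. So for small $\epsilon$, each step of the Gieseker Harder--Narasimhan filtration of $E\in\fN^{A_t}(v_n)$ for $A_{t'}$ has the same slope $\mu_{A_t}$ as $E$. This also holds when $t'=t$.

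By (B), each proper step, and each factor of a nontrivial filtration, is then a summand in a decomposition of $v_n$ which is critical at $t$. By \eqref{num1} there are finitely many such summands $w$. By Step 2, we may assume $\fM^{A_{t'}}(w)\subset\fN^{A_t}(w)$ for all of them, and for $w=v_n$. Hence $\fN^{A_t}(v_n)$ is a union of whole Harder--Narasimhan strata for $A_{t'}$, including $\fM^{A_{t'}}(v_n)$, and Theorem \ref{loc} applies.

On the centre of an unstable stratum, scale the first factor, of class $w$. Then $\lambda(u)$ has weight $\chi(w\cdot u)$, and $\tau_k(\alpha)$ has weights $0$ and $k$. So the weights of $F$ are at most $\chi(w\cdot u)+D$. By \eqref{wt} and \eqref{van}, the stratum contributes zero. This proves \eqref{cross}.

\smallskip\noindent
\emph{Step 4.} By \eqref{cross} and Step 2, $\chi(\fN^{A_t}(v_n),F)$ is the same for all rational $t\in I$, and equals $\chi(\fM^H(v_n),F)$. This proves (a).

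In case (b), take $t>0$ smaller than all walls. By Step 2, any $E\in\fN^{A_t}(v_n)$ is $\mu_f$-semistable, so its restriction to the generic fibre is semistable. A semistable bundle on $\bP^1$ has integer slope, whereas $r\nmid c_1\cdot f$. Thus $\fN^{A_t}(v_n)=\emptyset$, proving (b).
\end{proof}

Proposition \ref{pol}(a) gives the last sentence of Theorem \ref{thm2}. From now on we choose $H$ with $K_S\cdot H<0$, and write
\[
Z(F)=Z_S(c_1;F)=\sum_{n\in\bZ}\chi(\fN^H(v_n),F)\,q^n\in\bQ((q)).
\]
We extend $Z$ linearly over $R$ to $\cD(S)\otimes R$. By Proposition \ref{pol}(a), the class of $Z(F)$ modulo $R$ does not depend on $H$, and we must show that it is zero.

Let $\cD_m(S)$ be the span of the monomials \eqref{mono} in which at most $m$ of the $\alpha_i$ have nonzero rank, with $\cD_{-1}(S)=0$. Then $\cD_0(S)$ is a subalgebra, and each $\cD_m(S)$ is a module over it. We will prove the following by induction on $m$.
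\begin{itemize}
\item[$(*)_m$] For every rational surface $S$, every $c_1$ and every $F\in\cD_m(S)$, we have $Z_S(c_1;F)\in R$.
\end{itemize}

\subsection{Modifications at a point}
\label{s32}

Put $P=\an{\pt}$, which has rank $r$, and $\fd=\lambda(\pt)=\det P$. Let $\cP\subset\cD_0(S)$ be the subalgebra generated by $\fd^{\pm1}$ and the $\tau_k(\pt)$. For $\epsilon=\pm1$, define
\begin{align*}
Y_\epsilon(z)&=\exp\Bigl(-\sum_{k\ge1}\tau_{\epsilon k}(\pt)\,z^k/k\Bigr),\\
T_\epsilon(z)&=\sum_{i\ge0}T_{\epsilon,i}\,z^i=Y_\epsilon(z)+q(-z)^r\fd^{\epsilon}\,Y_\epsilon(z)^{-1}.
\end{align*}
Thus $Y_1(z)=\sum_i(-z)^i\Lambda^iP$ and $Y_1(z)^{-1}=\sum_iz^i\Sym^iP$. The same formulae hold for $Y_{-1}$ with $P^\vee$ in place of $P$. Each $T_{\epsilon,i}$ lies in $\cP[q]$. The next result says that $T_\epsilon(z)$ behaves as a polynomial of degree $r$ with invertible leading coefficient.

\begin{prop}
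\label{point}
Assume $(*)_{m-1}$. For $F\in\cD_m(S)$ and\/ $\epsilon=\pm1,$
\[
Z\bigl(F\cdot(T_{\epsilon,r}-(-1)^r\fd^\epsilon)\bigr)\in R,\qquad Z(F\cdot T_{\epsilon,i})\in R\quad\text{for }i>r.
\]
\end{prop}

\begin{proof}
Fix $x\in S$, and abbreviate $\fN_n=\fN^H(v_n)$. Let $\fH$ be the stack of exact sequences
\[
0\to E'\to E\to\cO_x\otimes\cL\to0,
\]
with $E\in\fN_n$ and $\cL$ a line. Modification at a point does not affect slope semistability, and a nonsplit extension of $\cO_x$ by a torsion-free sheaf is torsion-free. So $\fH$ has two descriptions as in Lemma \ref{proj}:
\begin{align*}
\varpi&:\fH=\bP\bigl(\RHom(\bE,\cO_x)\bigr)\to\fN_n, &&\cL=\cO(1),\\
\varpi'&:\fH=\bP\bigl(\RHom(\cO_x,\bE)[1]\bigr)\to\fN_{n+1}, &&\cL=\cO(-1).
\end{align*}
Both complexes have amplitude $[0,1]$. Their K-theory classes are $P^\vee$ and $-P$.

In the first description, $\fH$ is the zero locus of a section of a vector bundle on a projective bundle. The cokernel of the derivative of this section is the cokernel of $\Ext^1(E,E)\to\Ext^1(E,\cO_x\otimes\cL)$. This injects into $\Ext^2(E,E')$, which vanishes by (S). Hence $\fH$ is smooth, with
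\[
\dim\fH=\dim\fN_n+r-1=\dim\fN_{n+1}-r-1.
\]
So Lemma \ref{proj} applies to both maps, and gives
\begin{align*}
\Pi_k&:=R\varpi_*\cL^k=\Sym^kP+(-1)^{r-1}\fd^{-1}\Sym^{-k-r}P^\vee,\\
\Pi'_k&:=R\varpi'_*\cL^k=(-1)^k\bigl(\Lambda^{-k}P^\vee-\fd^{-1}\Lambda^{k+r}P\bigr).
\end{align*}
We regard these as elements of $\cP$.

On $\fH$ we have $\varpi^*\an{\alpha}=\varpi'^*\an{\alpha}+(\rank\alpha)\cL$. Therefore
\[
\varpi^*F=\varpi'^*F+\sum_s\cL^s\,\varpi'^*F_s,
\]
a finite sum, with $F_s\in\cD_{m-1}(S)$ independent of $n$. Computing $\chi(\fH,\cL^k\varpi^*F)$ in two ways yields
\[
qZ(F\,\Pi_k)=Z(F\,\Pi'_k)+\sum_sZ(F_s\,\Pi'_{k+s}).
\]
By $(*)_{m-1}$, it follows that
\begin{equation}
Z\bigl(F\cdot(\Pi'_k-q\Pi_k)\bigr)\in R\qquad\text{for all }k\in\bZ.
\label{ds}
\end{equation}
Finally, for $i\ge0$ and with $\delta_{i0}$ the Kronecker symbol,
\begin{align*}
T_{1,r+i}-\delta_{i0}(-1)^r\fd&=(-1)^{r+1}\fd\,(\Pi'_i-q\Pi_i),\\
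T_{-1,r+i}-\delta_{i0}(-1)^r\fd^{-1}&=\Pi'_{-r-i}-q\Pi_{-r-i}.
\end{align*}
The proposition follows from \eqref{ds} for $F\fd$ and for $F$.
\end{proof}

\subsection{Wall-crossing on a blow-up}
\label{s33}

Use the notation of \S\ref{s24}. For $c_1\in\Pic(X)$, $F\in\cD(X)$ and $a\in\bZ\cup\{\infty\}$, put
\[
Z^a(c_1;F)=\sum_{n\in\bZ}\chi(\fN^a(v_n),F)\,q^n.
\]
We write $\rho_a=c_1\cdot C+ra$. By Proposition \ref{pol}(a), $Z^\infty(c_1;F)$ differs from $Z_X(c_1;F)$ by a Laurent polynomial.

For a monomial \eqref{mono} on $X$, put $d(F)=c_1(u)\cdot C$. Let $D^\pm(F)$ be the sum of $|k_i|$ over those $i$ with $\pm k_i>0$ and $\alpha_i\notin\bZ\cdot\pt$, and put
\[
\|F\|=|d(F)|+D^+(F)+D^-(F).
\]
Multiplying $F$ by a monomial in the generators of $\cP$ changes none of these numbers.

We apply Theorem \ref{loc} to both stratifications in Proposition \ref{blow}(c). Their centres are products of $B\GL(U)$ with $\fN^a(v-je_a)$ and $\fN^{a+1}(v-je_a)$ respectively. On either centre, $F$ restricts to
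\begin{equation}
F_U=\lambda(u)\,(\det U)^{d(F)}\prod_{i=1}^l\bigl(\tau_{k_i}(\alpha_i)+\chi(e_a\cdot\alpha_i)\,\psi^{k_i}U\bigr).
\label{res}
\end{equation}
Using \eqref{Va} to identify $N_\gamma$ and $Q_\gamma$, we obtain
\begin{equation}
\sum_{j\ge0}\chi\bigl(\fN^a(v-je_a),\Phi^-_jF\bigr)=\sum_{j\ge0}\chi\bigl(\fN^{a+1}(v-je_a),\Phi^+_jF\bigr),
\label{wc}
\end{equation}
both sides being $\chi(\fW^a(v),F)$. Here $\Phi^\pm_0F=F$. Up to signs, with $\dim U=j$,
\begin{align*}
\Phi^-_jF&=\Bigl[F_U\,(\det V_a)^{-j}(\det U)^{\rho_a+j}\Sym\bigl((V_a^\vee+V_{a+1}^\vee)\otimes U\bigr)\Bigr]^{\GL(U)},\\
\Phi^+_jF&=\Bigl[F_U\,(\det V_{a+1})^{j}(\det U)^{-\rho_a-r-j}\Sym\bigl((V_a+V_{a+1})\otimes U^\vee\bigr)\Bigr]^{\GL(U)}.
\end{align*}

Expand the product in \eqref{res}. Consider the term in which $\psi^{k_i}U$ is chosen for $i$ in a subset $J\subset\{1,\ldots,l\}$. Invariance under scalars in $\GL(U)$ selects a single symmetric power $\Sym^s$, where
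\begin{align}
s&=-j\bigl(\rho_a+j+d(F)\bigr)-\textstyle\sum_{i\in J}k_i &&\text{for }\Phi^-_j,
\label{sminus}\\
s&=-j\bigl(\rho_a+r+j-d(F)\bigr)+\textstyle\sum_{i\in J}k_i &&\text{for }\Phi^+_j.
\label{splus}
\end{align}
The term is zero if $s<0$. Since $\chi(e_a\cdot\pt)=0$, it is also zero if $\alpha_i\in\bZ\cdot\pt$ for some $i\in J$.

Writing $\Sym^s$ as a polynomial in Adams operations, we see that $\Phi^\pm_jF$ is an element of $\cD(X)$, independent of $c_2(v)$. Each of its monomials is obtained from $F$ by three operations. We delete the factors indexed by $J$. We add $\pm jC$ to $c_1(u)$. And we insert factors $\tau_k(\alpha)$ with $\rank\alpha=0$ and $\pm k>0$, whose $|k|$ sum to $s$. In particular, $\Phi_j^\pm$ preserves $\cD_m(X)$.

\begin{prop}
\label{trans}
{\bf(a)} If\/ $F$ is a monomial with $\|F\|\le\rho_a,$ then $Z^a(c_1;F)=Z^\infty(c_1;F)$.
\smallskip

\noindent{\bf(b)} For any $a\in\bZ$ and\/ $F\in\cD_m(X),$ the series $Z^a(c_1;F)$ is a finite $\bQ[q^{\pm1}]$-linear combination of series $Z^\infty(c_1';F')$ with $F'\in\cD_m(X)$.
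\end{prop}

\begin{proof}
In (a), the right hand sides of \eqref{sminus} and \eqref{splus} are negative for all $j\ge1$, and they remain so when $a$ is increased. So \eqref{wc} gives $Z^a(c_1;F)=Z^b(c_1;F)$ for all integers $b\ge a$. Now apply Proposition \ref{blow}(d) to each coefficient.

For (b), equation \eqref{wc} gives
\[
Z^a(c_1;F)=\sum_{j\ge0}q^{\nu_j}Z^{a+1}(c_1-jC;\Phi^+_jF)-\sum_{j\ge1}q^{\nu_j}Z^a(c_1-jC;\Phi^-_jF),
\]
for integers $\nu_j$ with $\nu_0=0$. Both sums are finite, by \eqref{sminus} and \eqref{splus}. Expand the insertions into monomials, and repeat. We must show that only finitely many steps with $j\ge1$ occur.

To a triple $(a,c_1,F)$ with $F$ a monomial, attach $\sigma^\pm=\rho_a\mp d(F)$. As $C^2=-1$, a step $\Phi^\pm_j$ has the following effect.
\begin{itemize}
\item A step $\Phi^-_j$ adds $2j$ to $\sigma^-$, and fixes $\sigma^+$ and $a$.
\item A step $\Phi^+_j$ adds $2j+r$ to $\sigma^+$, adds $r$ to $\sigma^-$, and adds $1$ to $a$.
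\item By \eqref{sminus} and \eqref{splus}, a step $\Phi^\pm_j$ replaces $D^\pm$ by at most
\[
D^\pm-j(\sigma^\pm+j)=D^\pm-\tfrac12\int_{\sigma^\pm}^{\sigma^\pm+2j}y\,dy,
\]
where $\sigma^\pm$ is the value before the step. It does not increase $D^\mp$.
\end{itemize}

Fix a sign, and let $\sigma_0,D_0$ be the initial values of $\sigma^\pm,D^\pm$. Consider the steps of this sign with $j\ge1$, along any sequence of steps giving a nonzero term. Their intervals $[\sigma^\pm,\sigma^\pm+2j]$ lie in $[\sigma_0,\infty)$ and have disjoint interiors. Since $D^\pm$ stays nonnegative, the integral of $y/2$ over their union is at most $D_0$. So the integral of $\max(y,0)/2$ is at most $B=D_0+\sigma_0^2/4$. Each interval has length at least $2$, so each lies in $[\sigma_0,B+2]$.

This bounds the number of such steps, and their values of $j$. It also bounds the values of $a$ at which they occur, as $\sigma^\pm$ increases by at least $r$ whenever $a$ increases by $1$. So after finitely many substitutions, only steps $\Phi_0^+$ remain possible. As in (a), each remaining $Z^b$ may then be replaced by $Z^\infty$.
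\end{proof}

Define $p^*:\cD(S)\to\cD(X)$ by $\tau_k(\alpha)\mapsto\tau_k(p^*\alpha)$ and $\lambda(u)\mapsto\lambda(p^*u)$.

\begin{prop}
\label{pull}
Assume $(*)_{m-1}$. For $c_1\in\Pic(S),$ $F\in\cD_m(S)$ and $\ell\in\{0,1\},$
\[
Z_S(c_1;F)-Z_X(p^*c_1-\ell C;p^*F)\in R.
\]
\end{prop}

\begin{proof}
We first compare $Z_S(c_1;F)$ with $Z^0(p^*c_1-\ell C;p^*F)$. Let $v=p^*v_n-\ell e_0$, with $v_n\in K(S)$. Then $\rho_0(v)=\ell$, $Rp_*v=v_n$ and $c_2(v)=n-\ell$. By the projection formula, the class $p^*F$ on $\fN^0(v)$ is the pullback of $F$ from $\fN^H(v_n)$. If $\ell=0$, these stacks are isomorphic by Proposition \ref{blow}(b), and the two series are equal.

If $\ell=1$, then $\fN^0(v)=\bP(\RHom(e_0,p^*\bE))$ over $\fN^H(v_n)$. This complex has amplitude $[0,1]$ and class $-P$. Also
\[
\dim\fN^0(v)=-\chi(v,v)=\dim\fN^H(v_n)-r-1.
\]
By Lemma \ref{proj}, the structure sheaf pushes forward to $1-\fd^{-1}\Lambda^rP=\Pi'_0$. Hence
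\[
Z^0(p^*c_1-C;p^*F)=q^{-1}Z_S(c_1;F\,\Pi'_0).
\]
Since $\Pi_0=1$, equation \eqref{ds} shows that this equals $Z_S(c_1;F)$ modulo $R$.

It remains to compare $Z^0$ with $Z^\infty$. We may take $F$ to be a monomial. Let $a\ge0$ and $j\ge1$. As $d(p^*F)=0$ and $\rho_a\ge0$, the term $J=\emptyset$ in $\Phi^\pm_jp^*F$ has $s<0$, so it vanishes. Moreover $\chi(e_a\cdot p^*\alpha)=(\rank\alpha)\chi(e_a)$. So every surviving term deletes a factor of nonzero rank, and $\Phi^\pm_jp^*F\in\cD_{m-1}(X)$.

By Proposition \ref{trans}(b) and $(*)_{m-1}$, the terms with $j\ge1$ in \eqref{wc} give series in $R$. Thus $Z^a(p^*c_1-\ell C;p^*F)$ is independent of $a\ge0$ modulo $R$. For large $a$ it equals $Z^\infty(p^*c_1-\ell C;p^*F)$, by Proposition \ref{trans}(a).
\end{proof}

\subsection{Changing the line bundle}
\label{s34}

For $\beta\in\Pic(X)$, let $\cD_m^\beta(X)$ be the span of the monomials \eqref{mono} in $\cD_m(X)$ with $c_1(u)=\beta$.

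\begin{prop}
\label{shift}
Assume $(*)_{m-1}$. Fix $c_1,\beta\in\Pic(X)$ and\/ $\epsilon=\pm1$. Suppose $Z_X(c_1;F)\in R$ for all\/ $F\in\cD_m^{\beta+\epsilon C}(X)$. Then the same holds for all\/ $F\in\cD_m^\beta(X)$.
\end{prop}

\begin{proof}
Fix a monomial $F\in\cD_m^\beta(X)$. With the notation of \S\ref{s32} for the surface $X$, define
\[
\mathcal J=\bigl\{g\in\cD_0(X)\otimes R:\ Z_X(c_1;Fhg)\in R\text{ for all }h\in\cP\bigr\}.
\]
This is a module over $\cP\otimes R$. We will show that $1\in\mathcal J$.

Write $V_a^{(1)}=V_a$ and $V_a^{(-1)}=V_a^\vee$. Define $b_k(a)\in\cD_0(X)$ by
\[
b(a,z)=\sum_{k\ge0}b_k(a)z^k=\exp\Bigl(-\sum_{k\ge1}\tau_{\epsilon k}(\cO_C(a-1))\,z^k/k\Bigr),
\]
so that $b_k(a)$ represents $(-1)^k\Lambda^kV_a^{(\epsilon)}$. In $K(X)$ we have $\cO_C(a-1)=\cO_C(-1)+a\cdot\pt$. Therefore
\begin{equation}
b(a,z)=b(0,z)\,Y_\epsilon(z)^a.
\label{bY}
\end{equation}
In particular, $b_k(a)$ is a polynomial in $a$ of degree $\le k$. Put $k_0=\|F\|+1$.

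\smallskip\noindent
\emph{Step 1. If\/ $k\ge k_0,$ then $b_k(a)\in\mathcal J$ for all\/ $a\in\bZ$.}

First take $a$ so large that $\rho_a\ge k+k_0$. On each $\fN^a(v_n)$, the complex $V_a$ is a vector bundle of rank $\rho_a$. So there
\[
\Lambda^kV_a^{(\epsilon)}\cong(\det V_a)^\epsilon\otimes\Lambda^{\rho_a-k}V_a^{(-\epsilon)}.
\]
For $h\in\cP$, this gives
\begin{equation}
Z^a\bigl(c_1;Fh\,\Lambda^kV_a^{(\epsilon)}\bigr)=Z^a\bigl(c_1;Fh\,\lambda(\cO_C(a-1))^\epsilon\,\Lambda^{\rho_a-k}V_a^{(-\epsilon)}\bigr).
\label{key}
\end{equation}
The insertion on the left is a combination of monomials $F'$ with $\|F'\|\le\|F\|+k\le\rho_a$. The one on the right is a combination of monomials with $\|F'\|\le\|F\|+1+\rho_a-k\le\rho_a$. By Proposition \ref{trans}(a), we may replace $Z^a$ by $Z^\infty$ on both sides of \eqref{key}. The insertion on the right lies in $\cD_m^{\beta+\epsilon C}(X)$, so both sides lie in $R$.

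Thus $b_k(a)\in\mathcal J$ for all large $a$. By interpolation, all coefficients of the polynomial $b_k$ lie in $\mathcal J$.

\smallskip\noindent
\emph{Step 2. Let $k\ge0,$ and suppose $b_{k'}(a)\in\mathcal J$ for all\/ $k'>k$ and all\/ $a$. Then $b_k(a)\in\mathcal J$ for all\/ $a$.}

By \eqref{bY} and the definition of $T_\epsilon$,
\[
b(a+1,z)+q(-z)^r\fd^\epsilon\,b(a-1,z)=T_\epsilon(z)\,b(a,z).
\]
Take the coefficient of $z^{k+r}$. Apply Proposition \ref{point} on $X$ to the elements $Fh\,b_i(a)\in\cD_m(X)$. This shows that, modulo $\mathcal J$,
\[
b_{k+r}(a+1)+(-1)^rq\,\fd^\epsilon b_k(a-1)\equiv\sum_{i=0}^{r-1}T_{\epsilon,i}\,b_{k+r-i}(a)+(-1)^r\fd^\epsilon b_k(a).
\]
The terms involving $b_{k'}$ with $k'>k$ lie in $\mathcal J$, and $\fd$ is a unit in $\cP$. Hence
\[
b_k(a)-q\,b_k(a-1)\in\mathcal J\qquad\text{for all }a\in\bZ.
\]
Let $\nabla g(a)=g(a)-g(a-1)$, acting on polynomials of degree $\le k$ with coefficients in the $R$-module $(\cD_0(X)\otimes R)/\mathcal J$. We have shown that $(1-q)+q\nabla$ kills $b_k$. But $\nabla$ is nilpotent and $1-q$ is a unit in $R$, so this operator is invertible. This proves Step 2.

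\smallskip
Descending induction on $k$ now gives $1=b_0(a)\in\mathcal J$.
\end{proof}

\subsection{Completion of the proof}
\label{s35}

The statement $(*)_{-1}$ is trivial. Assume $(*)_{m-1}$, and let $c_1\in\Pic(S)$ and $F\in\cD_m(S)$.

By Proposition \ref{pull} with $\ell=0$, we may replace $S$ by any iterated blow-up, pulling back $c_1$ and $F$. So we may assume there is a birational morphism $S\to\bP^2$. Let $A$ be the pullback of the class of a line. Let $p:X\to S$ be the blow-up at a point where $S\to\bP^2$ is a local isomorphism. The pencil of lines through this point gives a morphism $X\to\bP^1$ with general fibre $\bP^1$, of class $f=p^*A-C$. We have
\[
C\cdot f=1,\qquad(p^*c_1-\ell C)\cdot f=c_1\cdot A-\ell.
\]
Since $r\ge2$, we can choose $\ell\in\{0,1\}$ so that $c_1'=p^*c_1-\ell C$ satisfies $r\nmid c_1'\cdot f$.

By Proposition \ref{pol}(b), $Z_X(c_1';F')$ is a Laurent polynomial for all $F'\in\cD_m^\beta(X)$, whenever $\beta\cdot f=r$. As $C\cdot f=1$, every class in $\Pic(X)$ differs from such a $\beta$ by an integer multiple of $C$. Applying Proposition \ref{shift} repeatedly, we find that $Z_X(c_1';F')\in R$ for all $F'\in\cD_m(X)$. Take $F'=p^*F$. Then Proposition \ref{pull} gives $Z_S(c_1;F)\in R$, which proves $(*)_m$.

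Thus $Z_S(c_1;F)\in R$ for all $F\in\cD(S)=\bigcup_m\cD_m(S)$. By Proposition \ref{pol}(a), for every ample $H$ the series in Theorem \ref{thm2} differs from $Z_S(c_1;F)$ by a Laurent polynomial. This proves Theorem \ref{thm2}, and with it Theorem \ref{thm1}.\qed

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{AJ} R. Anderson and D. Joyce, {\it The Pandharipande--Thomas rationality conjecture for superpositive curve classes on projective complex\/ $3$-manifolds}, arXiv:2604.05664, 2026.

\bibitem{Arb} N. Arbesfeld, {\it K-theoretic descendent series for Hilbert schemes of points on surfaces}, SIGMA 18 (2022). arXiv:2201.07392.

\bibitem{Dan} G. Danila, {\it R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002), 1--33.

\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, {\it On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001), 81--100.

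\bibitem{Got} L. G\"ottsche, {\it Verlinde-type formulas for rational surfaces}, J. Eur. Math. Soc. 22 (2020), 151--212. arXiv:1609.07327.

\bibitem{GK} L. G\"ottsche and M. Kool, {\it Virtual Segre and Verlinde numbers of projective surfaces}, J. London Math. Soc. 106 (2022), 2562--2608.

\bibitem{GKW} L. G\"ottsche, M. Kool and R.A. Williams, {\it Verlinde formulae on complex surfaces: K-theoretic invariants}, Forum Math. Sigma 9 (2021). arXiv:1903.03869.

\bibitem{GNY} L. G\"ottsche, H. Nakajima and K. Yoshioka, {\it K-theoretic Donaldson invariants via instanton counting}, Pure Appl. Math. Q. 5 (2009), 1029--1111. math/0611945.

\bibitem{GY} L. G\"ottsche and Y. Yuan, {\it Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, J. Algebraic Geom. 28 (2019), 43--98. arXiv:1512.06648.

\bibitem{HL1} D. Halpern-Leistner, {\it Remarks on\/ $\Theta$-stratifications and derived categories}, arXiv:1502.03083, 2015.

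\bibitem{HL2} D. Halpern-Leistner, {\it A categorical perspective on non-abelian localization}, preprint, 2025.

\bibitem{HuLe} D. Huybrechts and M. Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{KM1} I. Karpov and M. Moreira, {\it Generalized K-theoretic invariants and wall-crossing via non-abelian localization}, arXiv:2512.22360, 2025.

\bibitem{NY2} H. Nakajima and K. Yoshioka, {\it Perverse coherent sheaves on blow-up. II. Wall-crossing and Betti numbers formula}, J. Algebraic Geom. 20 (2011), 47--100.

\bibitem{NY3} H. Nakajima and K. Yoshioka, {\it Perverse coherent sheaves on blow-up. III. Blow-up formula via wall-crossing}, Kyoto J. Math. 51 (2011), 263--335.

\bibitem{Neg} A. Negu\c t, {\it Shuffle algebras associated to surfaces}, Selecta Math. 25 (2019), no.~36.

\bibitem{Nek} N. Nekrasov, {\it BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and\/ $qq$-characters}, J. High Energy Phys. 03 (2016), 181.

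\bibitem{Nit} N. Nitsure, {\it Schematic Harder--Narasimhan stratification}, Internat. J. Math. 22 (2011), 1365--1373.

\bibitem{Orl} D. Orlov, {\it Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. 41 (1993), 133--141.

\bibitem{Tel} C. Teleman, {\it The quantization conjecture revisited}, Ann. of Math. 152 (2000), 1--43.

\bibitem{TW} C. Teleman and C.T. Woodward, {\it The index formula for the moduli of\/ $G$-bundles on a curve}, Ann. of Math. 170 (2009), 495--527.

\bibitem{Yua} Y. Yuan, {\it Strange duality on\/ $\bP^2$ via quiver representations}, Adv. Math. 377 (2021), 107469.

\end{thebibliography}
\end{document}
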